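\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\z}{\mathfrak z}
\newcommand{\hj}{\hat\jmath}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{From weak coupling to heat conduction in noisy oscillator chains}
\author{Claude}
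\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a chain of anharmonic oscillators or rotors with coupling strength $\eps$, perturbed by random flips of the velocities. We prove that its thermal conductivity is $\eps^2\kappa^*+o(\eps^2)$, where $\kappa^*$ is the conductivity of the energy exchange diffusion associated with the van Hove limit. The weak coupling, large size and long time limits can be taken in any order. This establishes the leading term of an expansion derived formally by Bernardin, Huveneers, Lebowitz, Liverani and Olla. For rotors we also show that $\kappa^*$ vanishes with the noise. The proofs rest on a commutator estimate which is uniform in the coupling and in the length of the chain, and on an approximation theorem for closed forms which needs no spectral gap.
\end{abstract}

\section{Introduction and Main Results}\label{sec:intro}

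One of the main routes towards Fourier's law \cite{BLR} goes through systems made of many nearly isolated cells. If the coupling has strength $\eps$, the energies of the cells move on the time scale $\eps^{-2}$, where they are expected to follow an autonomous stochastic dynamics. One computes the conductivity of this dynamics and, after multiplying by $\eps^2$, takes it as the conductivity of the original system. This two-step procedure was put forward by Gaspard and Gilbert \cite{GG} and is reviewed in \cite{Olla}. It tacitly exchanges the limit $\eps\to0$ with the large size and long time limits. Our aim is to justify this exchange for the chain with Hamiltonian
\[
H=\sum_{x=1}^n h_x+\eps\sum_{x=1}^{n-1}V(r_x),\qquad h_x=\tfrac12p_x^2+W(q_x),\qquad r_x=q_{x+1}-q_x ,
\]
under either of the following assumptions.
\begin{itemize}
\item[(O)] \emph{Oscillators.} Here $q_x\in\R$, and $W\ne0$ is an even polynomial with nonnegative coefficients and $W(0)=0$. The potential $V\ge0$ is smooth and even, $\inf V''>0$, and all derivatives of $V$ grow at most polynomially.
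\item[(R)] \emph{Rotors.} Here $q_x\in\R/2\pi\Z$, $W=0$ and $V(r)=1-\cos r$.
\end{itemize}
Case (O) contains the $\phi^4$ chain and pinned chains with Fermi--Pasta--Ulam coupling. Each momentum changes sign at rate $\gamma/2$, and both ends are attached to Langevin baths with friction $\eta>0$. We set the temperature to $1$, which is no restriction by scaling. If $\sigma_x$ denotes the flip of $p_x$, the generator is
\begin{equation}\label{e:gen}
L=A-\gamma N+\eta\sum_{x\in\{1,n\}}(\partial_{p_x}^2-p_x\partial_{p_x}),\qquad A=\sum_xA_x,\qquad N=\tfrac12\sum_x(1-\sigma_x),
\end{equation}
where $A_x=p_x\partial_{q_x}-(\partial_{q_x}H)\partial_{p_x}$. The measure $\mu\propto e^{-H}dq\,dp$ is invariant, and $\scal{\cdot,\cdot}$, $\|\cdot\|$ refer to $L^2(\mu)$. The total energy current and the Green--Kubo conductivity at frequency $\lambda>0$ are
\begin{equation}\label{e:kappa}
J=\eps\sum_{x=1}^{n-1}\hj_x,\quad \hj_x=-\tfrac12(p_x+p_{x+1})V'(r_x),\qquad
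\kappa_n(\eps,\lambda)=\frac1n\scal{J,(\lambda-L)^{-1}J}.
\end{equation}

Three limits of \eqref{e:kappa} are of interest. Sending $n\to\infty$ and then $\lambda\to0$ defines the Green--Kubo conductivity of the infinite chain; see \cite{BO,BHLLO}. Sending $\lambda\to0$ at fixed $n$ gives, up to the factor $n/(n-1)^2$, the linear response formula for the conductance between the two baths \cite{KDN}.

The third is the van Hove limit, in which $\eps\to0$ with $n$ and $\lambda/\eps^2$ fixed. Liverani and Olla \cite{LO} carried it out for noisy oscillators, and Dolgopyat and Liverani \cite{DL} for deterministic chaotic cells. It leads to a reversible diffusion for the energies, with Dirichlet form
\begin{equation}\label{e:form}
\sum_x\E\bigl[a_x(D_xf)^2\bigr],\qquad a_x=a(h_x,h_{x+1}),\qquad D_x=\partial_{h_{x+1}}-\partial_{h_x}.
\end{equation}
Here $\E$ is expectation under the product measure $\mu_0$ which makes the cells $(q_x,p_x)$, $x\in\Z$, independent with density proportional to $e^{-h_x}$. The function $a(h_0,h_1)$ is the time integral of the autocorrelation of $\hj_0$ for two uncoupled cells with flips and with energies $h_0,h_1$. It is computed in \eqref{e:a}.

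Let $\tau_x$ be the shift, and let $\cG$ consist of the smooth functions of finitely many energies which are bounded together with all their derivatives. The conductivity of \eqref{e:form} is given by the usual variational formula \cite{Spohn}
\begin{equation}\label{e:kstar}
\kappa^*=\inf_{G\in\cG}\E\bigl[a_0(1+D_0\Gamma_G)^2\bigr],\qquad \Gamma_G=\sum_{x\in\Z}\tau_xG .
\end{equation}
Macroscopic energy fluctuations for diffusions of this type are studied in \cite{LOS}.

The work closest to ours is that of Bernardin, Huveneers, Lebowitz, Liverani and Olla \cite{BHLLO}. They expand the conductivity of the infinite chain as a formal power series in $\eps$. They identify its leading coefficient, again formally, with the van Hove conductivity and with the conductivity measured between two reservoirs. To our knowledge, neither identification has been proved. The difficulty is that a long chain has modes which relax on times far longer than $\eps^{-2}$. These are invisible in the van Hove limit, and could in principle lower the conductivity at leading order. Our first result shows that they do not.

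\begin{theorem}\label{thm:main}
Assume \textup{(O)} or \textup{(R)}, and fix $\gamma,\eta>0$. Then
\[
\eps^{-2}\kappa_n(\eps,\lambda)\longrightarrow\kappa^*\qquad\text{as}\quad\eps\to0,\quad n\to\infty,\quad\lambda/\eps^2\to0 .
\]
No further relation between the three parameters is required.
\end{theorem}

Since the limit is a joint one, it contains the following statements.

\begin{corollary}\label{cor:main}
Let $\kappa(\eps)$ be any limit point of $\kappa_n(\eps,\lambda)$ as first $n\to\infty$ and then $\lambda\to0$. Let $\kappa_n(\eps)$ be any limit point as $\lambda\to0$ at fixed $n$. Then
\[
\lim_{\eps\to0}\eps^{-2}\kappa(\eps)=\kappa^*,\qquad\lim_{\eps\to0,\;n\to\infty}\eps^{-2}\kappa_n(\eps)=\kappa^* .
\]
\end{corollary}

The second identity is Fourier's law in linear response, to leading order in the coupling. A further question raised in \cite{BHLLO} is how the leading coefficient behaves when the noise is removed. For rotors it is shown there to remain bounded. We prove that it vanishes, although its static part $\E a_0$ does not.

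\begin{theorem}\label{thm:bounds}
One has $0<\kappa^*<\infty$. In case \textup{(R)} there are constants $c,C>0$ such that, for $0<\gamma\le1$,
\[
c\gamma\le\kappa^*\le C\sqrt\gamma\qquad\text{and}\qquad\E a_0\ge c .
\]
\end{theorem}

\begin{remark}
We obtain no rate in Theorem~\ref{thm:main}, and nothing about the higher terms of the expansion in \cite{BHLLO}. The conductivity is always understood in the sense of \eqref{e:kappa}; we do not construct steady states with unequal bath temperatures.
\end{remark}

The strategy is adapted from Hairer and Pavliotis \cite{HP}, who proved that averaging and homogenization commute for one weakly damped particle in a periodic potential. They bound the diffusion coefficient from both sides by testing the Poisson equation against functions adapted to the two parts of the generator. They also recover the derivatives missing from the noise through commutators, keeping track of the small parameter. We do the same for
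\begin{equation}\label{e:poisson}
(\lambda-L)\phi=J,\qquad u=X+\phi,\qquad X=\sum_{x=1}^nx\,h_x+\eps\sum_{x=1}^{n-1}(x+\tfrac12)V(r_x).
\end{equation}
Note that $AX=J$. The relevant commutators are $A-\sigma_xA\sigma_x=2A_x$ and
\begin{equation}\label{e:comm}
[A_x,A_{x+1}]=\eps V''(r_x)\,Y_x,\qquad Y_x=p_x\partial_{p_{x+1}}-p_{x+1}\partial_{p_x}.
\end{equation}
Their use to generate exchanges of energy goes back to ergodicity arguments such as \cite{FFL}. Here the factor $\eps$ in \eqref{e:comm} exactly matches the size of the dissipation in \eqref{e:poisson}.

Two technical results are needed. Let $\cF$ be the set of smooth functions of finitely many cells all of whose derivatives grow at most polynomially. Put $\pi_x=p_x^2p_{x+1}^2$. Let $\cT$ be the space of functions $f=\pi_0f'$ with $f'\in\cF$ even in every momentum. In case (R) we also require $f$ to vanish when $p_0^2+p_1^2$ is small enough. We extend $D_x$ to phase space as $Y_x/(p_xp_{x+1})$. Its adjoint, for both $\mu$ and $\mu_0$, is
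\[
D_x^*f=-Y_x\bigl(f/(p_xp_{x+1})\bigr).
\]
Call $x$ \emph{admissible} for $f$ if $\tau_xf$ depends only on the cells $1,\dots,n$. The first result bounds the energy gradients of $u$, in the weak sense, uniformly in all parameters.

\begin{proposition}\label{prop:uniform}
For every $f\in\cT$ there is a constant $C$ such that
\begin{equation}\label{e:uniform}
\Bigl|\sum_{x\in I}\scal{D_x^*\tau_xf,u}\Bigr|\le C\sqrt{n|I|}
\end{equation}
for all small $\eps$, all $\lambda\le1$, all $n$ and every set $I$ of admissible sites.
\end{proposition}

In \cite{HP} the exchange of limits is completed by a spectral gap which is uniform in the small parameter. No such gap exists for a long chain, and the next theorem takes its place. Let $\cB_\Lambda$ be the $\sigma$-field of the cells in $\Lambda$. Let $\zeta$ be a function of $(h_x)_{x\in\Z}$ with $\E[a_0\zeta^2]<\infty$, and write $\zeta_x=\tau_x\zeta$. We say that $\zeta$ is \emph{closed} if
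\[
D_y\E[\zeta_x|\cB_\Lambda]=D_x\E[\zeta_y|\cB_\Lambda]
\]
as distributions on $(0,\infty)^\Lambda$, whenever $\Lambda$ is a finite interval containing $x,x+1,y,y+1$.

\begin{theorem}\label{thm:closed}
If $\zeta$ is closed, there are $c\in\R$ and $G_i\in\cG$ such that $\E[a_0(\zeta-c-D_0\Gamma_{G_i})^2]\to0$.
\end{theorem}

Results of this kind are due to Varadhan \cite{Var}; see also \cite{KL,OS}. Their proofs use a sharp spectral gap in finite boxes. Our coefficient $a$ may degenerate at both low and high energies, and we know of no such estimate for it. We keep Varadhan's localization by conditional expectations, but replace the gap by a proof that the potential of $\zeta$ is small in probability.

Section~\ref{sec:vanhove} computes and estimates $a$. Section~\ref{sec:GK} proves Theorem~\ref{thm:main}, assuming the technical results, and Section~\ref{sec:estim} proves Theorem~\ref{thm:bounds}. The estimates on $u$ are obtained in Section~\ref{sec:resolvent}, and Theorem~\ref{thm:closed} in Section~\ref{sec:closed}.

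\section{The van Hove Scaling: Two Uncoupled Cells}\label{sec:vanhove}

We write $\bar A_x$ and $\bar A$ for $A_x$ and $A$ at $\eps=0$, and $\E[\cdot|h]$ for the average at fixed energies. A function has \emph{type} $I$ if it is odd in $p_x$ for $x\in I$ and even in the other momenta. Different types are orthogonal for $\mu$ and for $\mu_0$. On type $I$ the operator $N$ acts as $|I|$, and $A_x$ changes only the parity in $p_x$.

Let $\omega(h)$ be the angular frequency of a cell with energy $h>0$. In case (O) define the amplitude $Q(h)>0$ by $W(Q)=h$, and in case (R) put $Q=1$. Then
\begin{equation}\label{e:omega}
\omega\text{ and }Q\text{ are nondecreasing},\qquad\omega^2\asymp h/Q^2,\qquad \frac{ch}{1+h}\le Q^2\le C(1+h).
\end{equation}
For (R) this is clear, since $\omega^2=2h$. For (O) it follows from
\[
\frac{2\pi}\omega=4\int_0^1\frac{Q\,ds}{\sqrt{2(W(Q)-W(sQ))}},
\]
because $W(Q)-W(sQ)\asymp(1-s^2)h$ and $Q^{-2}(W(Q)-W(sQ))$ is nondecreasing in $Q$. The law $\nu$ of $h_0$ has density $\nu'(h)\propto e^{-h}/\omega(h)$.

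We choose an orthonormal basis $(c_k)_{k\ge0}$ of the functions on an energy shell which are even in $p$, with $c_0=1$ and $\bar A^2c_k=-\omega_k^2c_k$. In case (O), $c_k=\sqrt2\cos k\vartheta$ and $\omega_k=k\omega$, where $\vartheta$ is the angle variable measured from the right turning point. In case (R), the $c_k$ with $k\geq 1$ enumerate $\sqrt2\cos jq$ and $\sqrt2\sin jq$ in order of increasing $j\ge1$, and $\omega_k=j\omega$. The functions $s_k=\bar Ac_k/\omega_k$, $k\ge1$, are orthonormal and odd in $p$. All of these are smooth on $\{h>0\}$.

Marking the quantities of cell $1$ by a prime, expand $V(r_0)=\sum V_{kl}c_kc_l'$. Then
\[
\hj_0=\tfrac12(\bar A_0-\bar A_1)V(r_0)=\sum_{k,l}\hj^{kl},\qquad\hj^{kl}=\tfrac12V_{kl}(\omega_ks_kc_l'-\omega_l'c_ks_l').
\]
For $k,l\ge1$ set
\[
\Delta_{kl}=\gamma(\omega_k^2+\omega_l'^2)+\frac{(\omega_k^2-\omega_l'^2)^2}{2\gamma},\qquad t_{kl}=\frac{V_{kl}\omega_k\omega_l'}{\Delta_{kl}},\qquad y_{kl}=\frac{\omega_l'^2-\omega_k^2}{2\gamma}\,t_{kl},
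\]
and put $t_{kl}=y_{kl}=0$ if $kl=0$. There is a smooth function $x_{kl}(h_0,h_1)$ such that
\begin{equation}\label{e:block}
\hj^{kl}+\bar A(x_{kl}c_kc_l'+y_{kl}s_ks_l')=\gamma t_{kl}(\omega_l's_kc_l'-\omega_kc_ks_l').
\end{equation}
Indeed, in the basis $s_kc_l'$, $c_ks_l'$, the term $\bar A(c_kc_l')$ is the vector $(\omega_k,\omega_l')$. The components of the two sides along $(\omega_l',-\omega_k)$ agree by the choice of $t_{kl}$.

Adding $t_{kl}(\omega_l's_kc_l'-\omega_kc_ks_l')$ to the function in brackets in \eqref{e:block} gives a solution of $(\gamma N-\bar A)\varphi=\hj^{kl}$. Pairing it with $\hj^{kl}$, we find
\begin{equation}\label{e:a}
a(h_0,h_1)=\sum_{k,l\ge1}\frac{(V_{kl}\omega_k\omega_l')^2}{\Delta_{kl}} .
\end{equation}
For rotors this reads
\begin{equation}\label{e:arot}
a(h,h')=\frac{\gamma hh'}{\gamma^2(h+h')+(h-h')^2}.
\end{equation}
Below we use only \eqref{e:a}, and not the convergence of the dynamics in the van Hove limit.

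The same computation supplies test functions for both directions of Theorem~\ref{thm:main}. For $M\ge2$, let $a^M$ and $\hj^M$ be the partial sums over $k,l\le M$. Define
\begin{equation}\label{e:Q}
\cQ(\Psi)=\E\Bigl[\gamma(\bar A_0\Psi)^2+\gamma(\bar A_1\Psi)^2+\tfrac1{2\gamma}\bigl((\bar A_0^2-\bar A_1^2)\Psi\bigr)^2\Bigr].
\end{equation}

\begin{lemma}\label{lem:test}
There are functions $\Phi^M$ and $\Psi^M$ of the cells $0,1$, smooth on $\{h_0,h_1>0\}$, with the following properties.
\begin{itemize}
\item[(i)] $\Phi^M$ is a sum of types $\emptyset$ and $\{0,1\}$. The function $\mathsf m=\hj^M+\bar A\Phi^M$ has zero average over the shell of either cell, and $\E[\gamma^{-1}\mathsf m^2+\gamma\Phi^MN\Phi^M|h]=a^M$.
\item[(ii)] $\Psi^M$ has type $\{0,1\}$ and $\E[p_0p_1V''(r_0)\Psi^M|h]=a^M$. For functions $\varphi$ of the energies, $\cQ(\varphi\Psi^M)=\E[a^M\varphi^2]$.
\end{itemize}
\end{lemma}

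\begin{proof}
Take $\Phi^M=\sum(x_{kl}c_kc_l'+y_{kl}s_ks_l')$ and $\Psi^M=-\sum t_{kl}s_ks_l'$, with sums over $k,l\le M$. Use \eqref{e:block}, orthonormality, and the expansion
\begin{equation}\label{e:ppV}
p_0p_1V''(r_0)=-\bar A_0\bar A_1V(r_0)=-\sum V_{kl}\omega_k\omega_l's_ks_l'.\qedhere
\end{equation}
\end{proof}

\begin{lemma}\label{lem:a}
There is an exponent $m\geq 1$ such that, with $w(h)=(1+h)^m$,
\begin{equation}\label{e:abounds}
\frac{hh'}{Cw(h)w(h')}\le a(h,h')\le C\min(h,h')\,w(h)w(h').
\end{equation}
On bounded sets, $a$ is comparable to a function which is nondecreasing in each variable. Moreover $a^M>0$ for $M\ge2$.
\end{lemma}

\begin{proof}
Put $a_*=\min(hQ(h')^2,h'Q(h)^2)$, which is nondecreasing in each variable and comparable to $hh'/\max(\omega,\omega')^2$. By \eqref{e:omega} it is enough to compare $a$ with $a_*$ up to powers of $1+h+h'$. The upper bound follows from $\Delta_{kl}\ge\gamma\max(\omega,\omega')^2$ and Parseval's identity for \eqref{e:ppV}. In case (R) the lower bound follows from \eqref{e:arot}.

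In case (O) we keep only the term $k=l=1$. Since $s_1$ has the sign of $p$, \eqref{e:ppV} gives
\[
|V_{11}\omega\omega'|\ge(\inf V'')\,\E[|p_0s_1|\,|h]\;\E[|p_1s_1'|\,|h].
\]
The virial identity and $qW'\ge2W$ give $\E[p^2|h]\ge h$. As $p^2\le2h$, we have $p^2\ge h/2$ on at least a quarter of the angles. Hence $|V_{11}\omega\omega'|\ge c\sqrt{hh'}$. Finally, $\Delta_{11}\le C(1+h+h')\max(\omega,\omega')^2$.
\end{proof}

Writing $\bar a(h)=\E a(h,h_1)$, we record the consequences
\begin{equation}\label{e:acons}
\E\frac{(1+p_z^4)\pi_0^2}{a_0}\le C,\qquad\E\frac{p_1^4}{a(h,h_1)}\le\frac{Cw(h)}h,\qquad\frac h{Cw(h)}\le\bar a(h)\le C\min(h,1)w(h).
\end{equation}
We also need a Poincar\'e inequality for one cell. For bounded, locally absolutely continuous $g$,
\begin{equation}\label{e:hardy}
\Var_\nu(g)\le C\int\min(h,1)\,g'(h)^2\,\nu(dh).
\end{equation}
Indeed, \eqref{e:omega} gives $\nu[h,\infty)\le\nu'(h)$ for all $h$, and $\nu(0,h)\le Ch\nu'(h)$ for $h\le1$. Integrating $(g-g(1))^2$ by parts on each side of $h=1$ and applying the Cauchy--Schwarz inequality yields \eqref{e:hardy}.

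\section{The Green--Kubo Regime}\label{sec:GK}

We start with two standard facts, on the Gibbs measure and on the weak form of \eqref{e:poisson}.

\begin{lemma}\label{lem:gibbs}
Let $f\in\cF$. As $\eps\to0$, one has $\mu(\tau_xf)\to\E f$, uniformly in $n$ and in admissible $x$. For small $\eps$ and any set $I$ of admissible sites, $\Var_\mu(\sum_{x\in I}\tau_xf)\le C|I|$.
\end{lemma}

\begin{proof}
Let $\mathsf K$ be the operator with kernel $e^{-\eps V(q'-q)}\le1$ on $L^2$ of the one-cell law of $q$. If $0\le\mathsf l\le2$ has mean one, then $\mathsf K\mathsf l\le1$ has mean at least $1-C\eps$. By induction, all normalized iterates of $\mathsf K$ applied to $1$ are bounded by $1+C\eps$. So the marginal of $\mu$ on $\ell$ consecutive cells has density at most $1+C_\ell\eps$ with respect to $\mu_0$, which gives the first claim.

The operator $\mathsf K$ is self-adjoint, and is within $C\eps$ of a rank one projection in Hilbert--Schmidt norm. Covariances of local functions therefore decay exponentially, uniformly in $n$ and small $\eps$.
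\end{proof}

The space $C_c^\infty$ is a core for $L$. To see this, mollify a distributional solution of $(1-L^*)v=0$ and test against $\chi(H/R)^2$ times the result. The cutoff commutes with $A$ and $N$, and its momentum gradient is $O(R^{-1/2})$, so Friedrichs' lemma gives $v=0$. The same cutoff shows that $\cF$ lies in the domains of $L$ and $L^*$. Set
\[
\cE(f,g)=\lambda\scal{f,g}+\gamma\scal{f,Ng}+\eta\sum_{x\in\{1,n\}}\scal{\partial_{p_x}f,\partial_{p_x}g},\qquad\cE(f)=\cE(f,f).
\]
Different types are orthogonal for $\cE$. Abbreviating $\kappa=\kappa_n(\eps,\lambda)$, we have
\begin{equation}\label{e:weak}
n\kappa=\scal{J,\phi}=\cE(\phi),\qquad\scal{A\psi,\phi}+\cE(\psi,\phi)=\scal{\psi,J}\quad(\psi\in\cF).
\end{equation}
Since $NJ=J$ and $\|J\|^2\le C\eps^2n$, it follows that
\begin{equation}\label{e:apriori}
\cE(\phi)=n\kappa\le C\eps^2n .
\end{equation}
In the rest of this section, limits are taken as in Theorem~\ref{thm:main}. The functions $\chi_R(h_0,h_1)$ are smooth cutoffs with values in $[0,1]$ and compact support in $(0,\infty)^2$, which tend to $1$ pointwise as $R\to\infty$.

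\subsection{The Upper Bound}

Let $g\in\cF$ be even under the simultaneous flip of all momenta. Then $\scal{g,J}=0$, and \eqref{e:weak} gives $n\kappa=\scal{J+Ag,\phi}+\cE(g,\phi)$. The first term involves only the odd part of $\phi$, on which $N\ge1$. The second involves only the even part. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:upper}
n\kappa\le\gamma^{-1}\|J+Ag\|^2+\cE(g).
\end{equation}

Fix $G\in\cG$, $M$ and $R$. Let $\Gamma$ be the sum of those translates of $G$ which depend only on the cells $2,\dots,n-1$. Put $\Gamma_x=\partial\Gamma/\partial h_x$, $\xi_x=1+\Gamma_{x+1}-\Gamma_x$ and $\Phi_x=\tau_x(\chi_R\Phi^M)$. We choose
\[
g=\Gamma+\eps\sum_{x=1}^{n-1}\Bigl(\tfrac12V(r_x)(\Gamma_x+\Gamma_{x+1})+\Phi_x\xi_x\Bigr)-\text{const},
\]
with the constant such that $\mu(g)=0$. Since $A\Gamma=\eps\sum_xV'(r_x)(p_x\Gamma_x-p_{x+1}\Gamma_{x+1})$, and since $\bar A$ annihilates functions of the energies,
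\[
J+Ag=\eps\sum_x(\hj_x+\bar A\Phi_x)\,\xi_x+\eps^2\mathsf r,\qquad\|\mathsf r\|^2\le Cn .
\]
Here $\hj_0+\bar A\Phi_0=\chi_R\mathsf m+(\hj_0-\chi_R\hj^M)$. By Lemma~\ref{lem:test}(i), the functions $\tau_x(\chi_R\mathsf m)\xi_x$ are orthogonal under $\mu_0$. The remainder $\hj_0-\chi_R\hj^M$ has types $\{0\}$ and $\{1\}$, and tends to $0$ in $L^2(\mu_0)$ as $M,R\to\infty$.

In $\cE(g)$, the first term is $O(\lambda n)=o(\eps^2n)$ by Lemma~\ref{lem:gibbs}. The bath terms are $O(\eps^2)$. The flip term sees only the components of $\eps\Phi_x\xi_x$ of type $\{x,x+1\}$, which are orthogonal.

All sums appearing in $\|J+Ag\|^2$ and $\scal{g,Ng}$ have finite range correlations, by orthogonality of types. Lemma~\ref{lem:gibbs} therefore allows us to replace $\mu$ by $\mu_0$ in the limit. Also $\xi_x=\tau_x(1+D_0\Gamma_G)$, except at boundedly many sites. From \eqref{e:upper} and Lemma~\ref{lem:test}(i), letting $M,R\to\infty$ last, we obtain
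\[
\limsup\eps^{-2}\kappa\le\E[a_0(1+D_0\Gamma_G)^2].
\]
Hence $\limsup\eps^{-2}\kappa\le\kappa^*$.

\subsection{The Lower Bound}

Take a sequence of parameters along which $\eps^{-2}\kappa$ converges to its lower limit $k_*$, and fix a free ultrafilter. For $f\in\cT$ define, along the ultrafilter,
\[
\z(f)=\lim\frac1n\sum_{x\text{ admissible}}\scal{D_x^*\tau_xf,u}.
\]
By Proposition~\ref{prop:uniform}, the limit is finite and is unchanged if $o(n)$ terms are omitted. In particular $\z$ is linear. Section~\ref{sec:resolvent} establishes two further properties.

\begin{proposition}\label{prop:z}
\textup{(i)} For $f\in\cT$ and $z\in\Z$, one has $\bar A_z(p_zf)\in\cT$ and $\z(\bar A_z(p_zf))=0$.

\textup{(ii)} Let $\Psi\in\cF$ have type $\{0,1\}$ and depend on the cells other than $0,1$ only through their energies. If $f=p_0p_1V''(r_0)\Psi$ belongs to $\cT$, then $\z(f)^2\le k_*\cQ(\Psi)$.
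\end{proposition}

We shall represent $\z$ by a closed form with $c=1$. Let $\cT_c$ be the span of those $f\in\cT$ which depend on a finite set $\Lambda\supset\{0,1\}$ of cells and have compact support in $\{h_z>0\text{ for all }z\in\Lambda\}$.

\begin{lemma}\label{lem:rep}
There is a closed $\zeta$ with $\E[a_0\zeta^2]\le k_*$ such that $\z(f)=\E[f\zeta]$ for all $f\in\cT_c$.
\end{lemma}

\begin{proof}
Suppose that $f\in\cT$ has compact support in $\{h_z>0\}$ as a function of the cell $z$, and has zero average over each shell of that cell. We claim that $\z(f)=0$. By Proposition~\ref{prop:z}(i), it suffices to write $f=\bar A_z(p_zf_1)$ with $f_1\in\cT$.

In case (R) take
\begin{equation}\label{e:rotprim}
f_1=p_z^{-2}\int_0^{q_z}f\,dq_z .
\end{equation}
In case (O), the odd primitive of $f/\omega$ in the angle of cell $z$ is smooth and odd in $p_z$. It therefore equals $p_zf_1$ with $f_1$ smooth and even. If $z\notin\{0,1\}$, then $f_1$ is divisible by $\pi_0$. If $z\in\{0,1\}$, then at $p_z=0$ we have $0=f=-W'(q_z)f_1$, with $W'(q_z)\ne0$ on the support. So $f_1$ is again divisible by $\pi_0$, and the claim follows.

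Now let $f\in\cT_c$, and average over one cell at a time. For $z\in\{0,1\}$, multiply the average by $p_z^2/\E[p_z^2|h]$ in order to stay in $\cT$. The claim gives
\[
\z(f)=\bar\z(\E[f|h]),\qquad\text{where}\quad\bar\z(\varphi)=\z\bigl(\varphi\,\pi_0/\E[\pi_0|h]\bigr).
\]
The functional $\bar\z$ is defined on the span of the spaces $C_c^\infty((0,\infty)^\Lambda)$, $\Lambda\supset\{0,1\}$. Apply Proposition~\ref{prop:z}(ii) to $\Psi=\varphi\Psi^M/a^M$. By Lemma~\ref{lem:test}(ii), we get $\bar\z(\varphi)^2\le k_*\E[\varphi^2/a^M]$. Letting $M\to\infty$ and using the Riesz theorem produces $\zeta$.

To see that $\zeta$ is closed, let $\Lambda$ contain $0,1,y,y+1$. Let $f$ be a smooth function of the cells in $\Lambda$, of type $\emptyset$, with compact support in $\{p_z\neq0\text{ for all }z\in\Lambda\}$. The fields $D_0$ and $D_y$ commute there, so $D_0^*D_y^*f=D_y^*D_0^*f$. Shifting the summation index in the definition of $\z$ gives $\z(D_y^*f)=\z(\tau_{-y}D_0^*f)$. This reads $\E[\zeta_0D_y^*f]=\E[\zeta_yD_0^*f]$.

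Thus the closedness relation holds as a distribution on $\{p_z\ne0\text{ for all }z\in\Lambda\}$. The energies form a submersion from this set onto $(0,\infty)^\Lambda$, so the relation holds on $(0,\infty)^\Lambda$. The other pairs of bonds follow by translation.
\end{proof}

\begin{lemma}\label{lem:slope}
For this $\zeta$, the constant in Theorem~\ref{thm:closed} is $c=1$.
\end{lemma}

\begin{proof}
Choose an even function $b\in C_c^\infty(\R\setminus\{0\})$ with $\Cov(b(p_0),p_0^2/2)=1$. In polar coordinates $(p_0,p_1)=\varrho(\cos t,\sin t)$ we have $Y_0=\partial_t$. Put
\[
F=-\int_0^t\bigl(b(\varrho\sin s)-b(\varrho\cos s)\bigr)ds,\qquad f=p_0p_1F .
\]
The integrand is even, $\pi$-periodic, and has zero integral over $[0,\pi/2]$. So $F$ is smooth, has type $\{0,1\}$ and vanishes near the origin. Hence $f\in\cT$ and
\[
D_0^*f=b(p_1)-b(p_0),\qquad\E f=\E[D_0^*f\cdot h_1]=1 .
\]
The sum defining $\z(f)$ telescopes to $\scal{b(p_n)-b(p_1),X+\phi}$. The contribution of $X$ is $n-1$. That of $\phi$ is $O(\eps\sqrt n)$, by the Gaussian Poincar\'e inequality in $p_1,p_n$ and by \eqref{e:apriori}. Therefore $\z(f)=1$.

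Next we show that $\z(f)=\E[f\zeta]$. Put $\Psi=F/V''(r_0)$ in case (O), and $\Psi=2F\cos r_0$ in case (R). In both cases
\[
\z\bigl((1-\chi_R)f\bigr)=\z\bigl(p_0p_1V''(r_0)(1-\chi_R)\Psi\bigr).
\]
In case (O) the two arguments are equal. In case (R) their difference has zero average in each of $q_0$ and $q_1$. Split it, by a partition of unity in $(p_0,p_1)$, into pieces vanishing near $p_0=0$ and near $p_1=0$. Then \eqref{e:rotprim} and Proposition~\ref{prop:z}(i) show that $\z$ annihilates each piece.

The cutoff commutes with $\bar A_0$ and $\bar A_1$, so $\cQ((1-\chi_R)\Psi)\to0$ by dominated convergence. Proposition~\ref{prop:z}(ii) gives $\z(f)=\lim_R\z(\chi_Rf)=\lim_R\E[\chi_Rf\zeta]$. This limit equals $\E[f\zeta]$, since $\E[f^2/a_0]<\infty$ by \eqref{e:abounds}.

Finally, for $G\in\cG$,
\[
\E[fD_0\Gamma_G]=\sum_x\E[(b(p_1)-b(p_0))\tau_xG]=0,
\]
because the sum telescopes. Theorem~\ref{thm:closed} now yields $1=\E[f\zeta]=c\,\E f=c$.
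\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:rep} and~\ref{lem:slope} and Theorem~\ref{thm:closed},
\[
k_*\ge\E[a_0\zeta^2]=\lim_i\E[a_0(1+D_0\Gamma_{G_i})^2]\ge\kappa^* .
\]
This matches the upper bound.
\end{proof}

\section{Estimates on the Effective Conductivity}\label{sec:estim}

\begin{proof}[Proof of Theorem~\ref{thm:bounds}]
Since $D_0^*\pi_0=p_1^2-p_0^2$, the telescoping argument just used gives $\E[\pi_0(1+D_0\Gamma_G)]=1$ for all $G\in\cG$. The Cauchy--Schwarz inequality and the choice $G=0$ show that
\begin{equation}\label{e:twosided}
\bigl(\E[\pi_0^2/a_0]\bigr)^{-1}\le\kappa^*\le\E a_0 .
\end{equation}
Both bounds are positive and finite by Lemma~\ref{lem:a}.

Now assume (R) and $\gamma\le1$. In the rest of the proof, constants do not depend on $\gamma$. By \eqref{e:arot} we have $\E[\pi_0^2/a_0]\le C/\gamma$, so $\kappa^*\ge c\gamma$. On the set $\{1\le h\le2,\ |h-h'|\le\gamma/2\}$ we have $a\ge c/\gamma$, which gives $\E a_0\ge c$.

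For the upper bound we remove the gradient from the resonant region $h_0\approx h_1$. This is a simple instance of the idea that isolated resonances do not transport energy \cite{DH}. Let $\varphi\in C_c^\infty(-2,2)$ satisfy $\varphi(t)=t$ on $[-1,1]$. Take $G=-\frac\delta2\varphi((h_1-h_0)/\delta)$ and write $\varphi_x'=\varphi'((h_{x+1}-h_x)/\delta)$. Then
\[
1+D_0\Gamma_G=1-\varphi_0'+\tfrac12(\varphi_1'+\varphi_{-1}').
\]
The density of $h_0$ is proportional to $h^{-1/2}e^{-h}$, so
\[
\E[a_0;\,|h_1-h_0|\ge\delta]\le\gamma\,\E\Bigl[\frac{h_0h_1}{(h_1-h_0)^2};\,|h_1-h_0|\ge\delta\Bigr]\le\frac{C\gamma}\delta .
\]
Moreover,
\[
a(h,h')\le\frac{\gamma h}{\gamma^2/2+(\sqrt h-\sqrt{h'})^2},
\]
and $\sqrt{h_1}$ has a bounded density. Hence $\bar a(h)\le Ch$, and
\[
\E[a_0\varphi_1'^2]\le C\,\E[h_1;\,|h_2-h_1|\le2\delta]\le C\delta .
\]
The same bound holds for $\varphi_{-1}'$. Thus $\kappa^*\le C(\gamma/\delta+\delta)$, and we take $\delta=\sqrt\gamma$.
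\end{proof}

\section{Resolvent Bounds}\label{sec:resolvent}

This section proves Propositions~\ref{prop:uniform} and~\ref{prop:z}. Let $\Pi_k$ be the projection onto the types of cardinality $k$. The basic estimate is the following.

\begin{lemma}\label{lem:basic}
If $\psi\in\cF$ and $\Pi_1\psi=\psi$, then
\[
\scal{\Pi_0A\psi,u}^2\le n\kappa\,\Bigl(\cE(\psi)+\frac1{2\gamma}\|\Pi_2A\psi\|^2\Bigr).
\]
\end{lemma}

\begin{proof}
We have $\scal{\psi,J}=-\scal{A\psi,X}$, so \eqref{e:weak} reads $\scal{A\psi,u}=-\cE(\psi,\phi)$. Now $A\psi=\Pi_0A\psi+\Pi_2A\psi$, and $X$ has type $\emptyset$. Therefore
\[
\scal{\Pi_0A\psi,u}=-\cE(\psi,\Pi_1\phi)-\scal{\Pi_2A\psi,\Pi_2\phi}.
\]
The claim follows from the Cauchy--Schwarz inequality and $\cE(\Pi_1\phi)+2\gamma\|\Pi_2\phi\|^2\le\cE(\phi)=n\kappa$.
\end{proof}

We apply this to two families of test functions.

\emph{First family.} Let $\Psi\in\cF$ have type $\{0,1\}$, and put
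\begin{equation}\label{e:psi}
\psi=\sum_{x\in I}(A_{x+1}-A_x)\tau_x\Psi .
\end{equation}
The function $A_{x+1}\tau_x\Psi$ has type $\{x\}$, and $A_x\tau_x\Psi$ has type $\{x+1\}$. By \eqref{e:comm}, with $f=p_0p_1V''(r_0)\Psi$,
\begin{equation}\label{e:exact}
\Pi_0A\psi=\sum_{x\in I}[A_x,A_{x+1}]\tau_x\Psi=-\eps\sum_{x\in I}D_x^*\tau_xf .
\end{equation}
This identity is exact for every $\eps$ and $n$. By orthogonality of types and Lemma~\ref{lem:gibbs}, $\cE(\psi)+\|\Pi_2A\psi\|^2\le C|I|$. Lemma~\ref{lem:basic} and \eqref{e:apriori} then show that
\begin{equation}\label{e:first}
\text{\eqref{e:uniform} holds for every }f\in V''(r_0)\,\cT .
\end{equation}

\emph{Second family.} Let $f\in\cT$ and $z\in\Z$. Then $A_z(p_zf)$, $\bar A_z(p_zf)$ and $\partial_{p_z}(p_zf)$ belong to $\cT$. In the coordinates $(q_x,p_x^2/2)$, the field $D_0$ has constant coefficients and does not differentiate the positions, while the coefficients of $p_z^{-1}A_z$ depend only on the positions. So these two fields commute. Taking adjoints and applying them to $p_z^2f$ gives
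\[
D_0^*A_z(p_zf)=A_z\psi',\qquad\psi'=p_z^{-1}D_0^*(p_z^2f).
\]
The function $\psi'$ belongs to $\cF$ and has type $\{z\}$, so $A_z\psi'=\Pi_0A\psi'$. Lemma~\ref{lem:basic} and \eqref{e:apriori} give
\begin{equation}\label{e:second}
\Bigl|\sum_{x\in I}\scal{D_x^*A_{x+z}\tau_x(p_zf),u}\Bigr|\le C\eps\sqrt{n|I|},
\end{equation}
whenever the sites in $I$ are admissible for $p_zf$. Both computations remain valid at the ends of the chain, where $A_x$ merely lacks one force term.

\begin{proof}[Proof of Proposition~\ref{prop:uniform}]
In case (O) we have $V''(r_0)\cT=\cT$, and \eqref{e:first} is the claim.

In case (R), a partition of unity reduces us to functions $f$ which vanish for small $|p_0|$, or for small $|p_1|$. The two situations are symmetric, and we treat the first. Put $f_1=p_0^{-2}f\sin r_0\in\cT$. Since $A_0\cos r_0=p_0\sin r_0$,
\[
f=f\cos^2r_0+p_0^2f_1\sin r_0=\bigl(f\cos r_0-A_0(p_0f_1)\bigr)\cos r_0+A_0(p_0f_1\cos r_0).
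\]
We use this identity at each site $x$, with the field $A_x$ of the finite chain. The first term is a combination of finitely many fixed elements of $V''(r_0)\cT$, with coefficients $1$ or $\eps$, so it is controlled by \eqref{e:first}. The second term is controlled by \eqref{e:second}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:z}]
The difference $(A_z-\bar A_z)(p_zf)$ is $\eps$ times a fixed element of $\cT$. So (i) follows from \eqref{e:second} and Proposition~\ref{prop:uniform}.

For (ii), take \eqref{e:psi} with $I$ the set of admissible sites. By \eqref{e:exact} and Lemma~\ref{lem:basic},
\[
\z(f)^2\le k_*\lim\frac1n\Bigl(\cE(\psi)+\frac1{2\gamma}\|\Pi_2A\psi\|^2\Bigr).
\]
The term containing $\lambda$ and the bath terms do not contribute to the limit. In the other terms, the correlations have finite range, and Lemma~\ref{lem:gibbs} allows us to set $\eps=0$.

At $\eps=0$, the translates of $\bar A_0\Psi$ and $\bar A_1\Psi$ are mutually orthogonal. The only pairs of equal type are translates of $\bar A_1\Psi$ and $\tau_{-1}\bar A_0\Psi$. These are orthogonal because $\bar A_1$ is antisymmetric and annihilates the second function. Finally,
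\[
\bar A(\bar A_1-\bar A_0)\Psi=(\bar A_1^2-\bar A_0^2)\Psi
\]
has type $\{0,1\}$, so its translates are orthogonal too. The limit is therefore $\cQ(\Psi)$.
\end{proof}

\section{Closed Forms}\label{sec:closed}

We now prove Theorem~\ref{thm:closed}. Only the product measure $\mu_0$ appears in this section. We write $\partial_x=\partial/\partial h_x$, $\E_x=\E[\cdot|\cB_{[1,x]}]$ and $\|f\|_x^2=\E[a_xf^2]$. Subtracting the constant $c=\E[\pi_0\zeta]$, we may assume that
\[
\E[\pi_0\zeta]=0 .
\]
The plan is to construct a potential for $\zeta$ on $\ell$ cells, to show that it is $o(\ell^{3/2})$ in probability, and to cut it off at the two ends.

Let $U$ be a bounded function of the energies. Integrating by parts in the angle of $(p_y,p_{y+1})$, and in $p_y$, gives
\begin{equation}\label{e:ibp}
\E[U(p_{y+1}^2-p_y^2)]=\E[\pi_yD_yU],\qquad\E[U(p_y^2-1)]=\E[p_y^2\partial_yU],
\end{equation}
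whenever the weak derivatives exist and the right hand sides are integrable. No boundary terms appear, because $U$ is bounded and the factors $p_yp_{y+1}$ and $p_y$ vanish where an energy can vanish. Both identities also hold conditionally on the variables which are not integrated.

If $\cB$ is generated by a set of cells containing $x$ but not $x+1$, the same integration by parts gives
\begin{equation}\label{e:edge}
\partial_x\E[Up_{x+1}^2|\cB]=\E[U(p_{x+1}^2-1)|\cB]-\E[p_{x+1}^2D_xU|\cB].
\end{equation}
The weight $p_{x+1}^2$ compensates the degeneracy of $a$ at low energy. Indeed, by \eqref{e:acons} and the Cauchy--Schwarz inequality, for any $f$,
\begin{equation}\label{e:local}
\min(h_x,1)\,\E[p_{x+1}^2|f|\,|\cB]^2\le Cw(h_x)\,\E[a_xf^2|\cB].
\end{equation}

\begin{lemma}\label{lem:erg}
There are numbers $\delta_\ell\to0$ with the following property. Let $|I|\le\ell$ and $|c_y|\le1$. Let $\cB$ be generated by cells other than $z$ and other than $y,y+1$ for $y\in I$. Then
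\[
\Bigl\|\,\E\Bigl[p_z^2\,\Bigl|\sum_{y\in I}c_y\pi_y\zeta_y\Bigr|\;\Big|\;\cB\Bigr]\Bigr\|_{L^2}\le\delta_\ell\,\ell .
\]
\end{lemma}

\begin{proof}
Given $\delta>0$, write $\zeta=\zeta'+\zeta''$, where $\zeta'$ is bounded and local, $\E[\pi_0\zeta']=0$, and $\|\zeta''\|_0\le\delta$. The contribution of $\zeta'$ is $O(\sqrt\ell)$, since the summands are centred and have finite range of dependence. For $\zeta''$, independence and \eqref{e:acons} give
\[
\E[p_z^2\pi_y|\zeta_y''|\,|\cB]^2\le C\,\E[a_y\zeta_y''^2|\cB].
\]
Its contribution is thus at most $C\delta\ell$.
\end{proof}

\subsection{Construction of the Potential}

On $(0,\infty)^{2\ell}$, the functions $\E_{2\ell}\zeta_x$, $1\le x<2\ell$, are locally square integrable. They define a closed form on almost every simplex of constant total energy. Integrating on each simplex gives a measurable function with these tangential derivatives. We truncate it at a sufficiently high level. This produces a bounded function $\mathsf u$ and an event $\Omega_\ell\in\cB_{[1,2\ell]}$, of probability at least $1-1/\ell$, such that
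\[
D_x\mathsf u=\tilde\zeta_x:=\mathbf 1_{\Omega_\ell}\,\E_{2\ell}\zeta_x,\qquad1\le x<2\ell .
\]

Nothing is known about the dependence of $\mathsf u$ on the total energy. We eliminate it by using the cells $\ell+1,\dots,2\ell$ as a reservoir. Put
\[
S=\sum_{x=1}^\ell(h_x-\E h_x),\qquad K=\sum_{y=\ell+1}^{2\ell}\tfrac12p_y^2 .
\]
The density of $K$ is $\mathsf g(K)\propto K^{\ell/2-1}e^{-K}$. Fix a smooth probability density $\mathsf f$ supported in $[-1,1]$, and define
\[
R=\frac{\sqrt\ell}{2K\mathsf g(K)}\,\mathsf f\Bigl(\frac{K+S-\ell/2}{\sqrt\ell}\Bigr),\qquad\rho=p_{\ell+1}^2R,\qquad v=\E_\ell[\rho\,\mathsf u].
\]
Then $v$ is a bounded function of $h_1,\dots,h_\ell$.

Fix $M\ge1$. In what follows $\ell$ is large depending on $M$, and only the constants written $C_M$ depend on $M$. On the set $\{|S|<3M\sqrt\ell\}$, Stirling's formula and $\E[p_{\ell+1}^2|K]=2K/\ell$ give
\begin{equation}\label{e:rho}
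R\le C_M,\qquad\frac{\ell R}{2K}\le C_M,\qquad\E_\ell\rho=1 .
\end{equation}

\begin{lemma}\label{lem:v}
On $\{|S|<3M\sqrt\ell\}$, one has $D_xv=\E_\ell[\rho\tilde\zeta_x]$ for $x<\ell$, and
\begin{equation}\label{e:dv}
\partial_\ell v=-\E_\ell[\rho\tilde\zeta_\ell]-\E_\ell\Bigl[\frac{\ell R}{2K}\sum_{y=\ell+1}^{2\ell-1}\frac{2\ell-y}\ell\,\pi_y\tilde\zeta_y\Bigr].
\end{equation}
\end{lemma}

\begin{proof}
The first formula holds because $D_xS=0$. For the second, apply \eqref{e:edge} at $x=\ell$ with the additional factor $R$. This gives
\[
\partial_\ell v=-\E_\ell[\rho\tilde\zeta_\ell]+\E_\ell\bigl[\mathsf u\,\bigl(p_{\ell+1}^2(R+\partial_SR-\partial_KR)-R\bigr)\bigr].
\]
The function $R$ is a function of $K+S$ times $K^{-\ell/2}e^K$. Hence $R+\partial_SR-\partial_KR=\ell R/2K$, and the factor multiplying $\mathsf u$ is
\[
\frac{\ell R}{2K}\Bigl(p_{\ell+1}^2-\frac{2K}\ell\Bigr)=-\frac{\ell R}{2K}\sum_{y=\ell+1}^{2\ell-1}\frac{2\ell-y}\ell\,(p_{y+1}^2-p_y^2).
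\]
The rotations $Y_y$ with $y>\ell$ preserve $K$ and $S$, so \eqref{e:ibp} yields \eqref{e:dv}.
\end{proof}

\subsection{Concentration of the Potential}

Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
\[
\Sigma=\sum_{x=1}^\ell w(h_x)^4,\qquad\Xi=\chi\Bigl(\frac S{M\sqrt\ell}\Bigr)\chi\Bigl(\frac\Sigma{2\E\Sigma}\Bigr).
\]
Then $\mathbb P(\Xi\ne1)\le CM^{-2}+o(1)$. On the support of $\Xi$,
\begin{equation}\label{e:good}
\max_{x\le\ell}w(h_x)\le C\ell^{1/4},\qquad\sum_{x\le\ell}w(h_x)\le C\ell .
\end{equation}
The derivatives of the second factor of $\Xi$ are bounded, and are supported on an event whose probability decays faster than any power of $\ell$. Terms containing them are negligible in all estimates below, and we omit them. The first factor is annihilated by $D_x$ for $x<\ell$. By Lemma~\ref{lem:v} and \eqref{e:rho},
\begin{equation}\label{e:Dv}
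\|\Xi D_xv\|_x\le C_M\qquad(x<\ell).
\end{equation}
We subtract a constant from $v$ so that its median is $0$. This does not change its derivatives.

\begin{lemma}\label{lem:conc}
One has $\ell^{-3/2}v\to0$ in probability.
\end{lemma}

\begin{proof}
Let $U=\Xi\arctan(\ell^{-3/2}v)$. We estimate the martingale differences $d_x=\E_xU-\E_{x-1}U$. For $x<\ell$ put
\[
\beta_x=\E_x[U(p_{x+1}^2-1)],\qquad\text{so that}\qquad\E_xU=\E_x[Up_{x+1}^2]-\beta_x .
\]
Apply \eqref{e:hardy} to $\E_x[Up_{x+1}^2]$ as a function of $h_x$. By \eqref{e:edge}, \eqref{e:local}, \eqref{e:good} and \eqref{e:Dv},
\begin{equation}\label{e:dx}
\E d_x^2\le C\,\E\beta_x^2+C\,\E[w(h_x)a_x(D_xU)^2]\le C\,\E\beta_x^2+C_M\ell^{1/4-3}.
\end{equation}

To bound $\beta_x$, we transport the factor $p_{x+1}^2-1$ to the site $\ell$ using \eqref{e:ibp}:
\[
\beta_x=\E_x\Bigl[p_\ell^2\,\partial_\ell U-\sum_{x<y<\ell}\pi_yD_yU\Bigr].
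\]
The derivative of the first factor of $\Xi$ contributes at most $C/(M\sqrt\ell)$. In the other terms, the derivative of the arctangent and the indicator $\mathbf 1_{\Omega_\ell}$ are bounded by $1$ and do not depend on $y$. Lemma~\ref{lem:v} and \eqref{e:rho} therefore give
\begin{align*}
|\beta_x|\le\frac C{M\sqrt\ell}+\frac{C_M}{\ell^{3/2}}\,\E_x\Bigl[\pi_\ell|\zeta_\ell|
&+p_\ell^2\,\Bigl|\sum_{\ell<y<2\ell}\frac{2\ell-y}\ell\pi_y\zeta_y\Bigr|\\
&+p_{\ell+1}^2\Bigl|\sum_{x<y<\ell}\pi_y\zeta_y\Bigr|\,\Bigr].
\end{align*}
The conditional expectation of the first term in the bracket is bounded in $L^2$, by \eqref{e:acons}. Lemma~\ref{lem:erg} applies to the other two. Hence, uniformly in $x<\ell$,
\[
\E\beta_x^2\le\frac C{M^2\ell}+\frac{C_M(\delta_\ell+\ell^{-1})^2}\ell .
\]

For the last difference we apply \eqref{e:hardy} directly to $U$. By \eqref{e:local} and \eqref{e:good}, the first term of \eqref{e:dv} contributes $C_M\ell^{1/4}$ to $\E[\min(h_\ell,1)\Xi^2(\partial_\ell v)^2]$. By \eqref{e:acons}, the second contributes $C_M\ell^2$. Thus $\E d_\ell^2\le C_M/\ell$.

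Summing over $x$ gives $\limsup\Var U\le CM^{-2}$, and therefore
\[
\limsup_{\ell\to\infty}\Var\bigl(\arctan(\ell^{-3/2}v)\bigr)\le CM^{-2}.
\]
The left hand side does not depend on $M$, so it vanishes. Since $v$ has median $0$, the lemma follows.
\end{proof}

\begin{corollary}\label{cor:vhat}
There are functions $\hat v$ of $h_1,\dots,h_\ell$, with \eqref{e:good} valid on their support, such that
\begin{equation}\label{e:vhat}
\sup|\hat v|=o(\ell^{3/2}),\qquad\sum_{x=1}^{\ell-1}\|D_x\hat v-\zeta_x\|_x^2=o(\ell).
\end{equation}
\end{corollary}

\begin{proof}
Fix $M$ and $\delta>0$. Let $\hat v$ be $\Xi$ times the truncation of $v$ at $\pm\delta\ell^{3/2}$. If $\zeta'$ is bounded and local, then Lemma~\ref{lem:v} and \eqref{e:rho} give, for $\sqrt\ell\le x\le\ell-\sqrt\ell$,
\[
\|\Xi(D_xv-\zeta_x)\|_x\le C_M\|\zeta-\zeta'\|_0+\bigl\|\Xi\,\zeta_x'\,\E_\ell[\rho\mathbf 1_{\Omega_\ell^c}]\bigr\|_x .
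\]
The last term tends to $0$, and $\zeta'$ is arbitrary. So the left hand side tends to $0$, uniformly over these $x$. For the remaining $x$ it is bounded.

It remains to consider $(1-\Xi\mathbf 1_{|v|<\delta\ell^{3/2}})\zeta_x$. By Lemma~\ref{lem:conc}, it is supported on an event of probability at most $CM^{-2}+o(1)$. Since $a_0\zeta^2$ is integrable, its norm is small for large $M$ and $\ell$, uniformly in $x$. We conclude by letting $M\to\infty$ and $\delta\to0$ sufficiently slowly with $\ell$.
\end{proof}

\subsection{Localization}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Fix $\theta\in(0,1/8)$ and put $k=\lfloor\theta\ell\rfloor$. For $k<r\le2k$, let $r'=\ell+1-r$ and $\cB=\cB_{[r,r']}$, and define
\[
g=\E[\hat v\,p_{r-1}^2p_{r'+1}^2|\cB].
\]
For $G=g/\ell$ we have
\begin{equation}\label{e:DG}
D_0\Gamma_G=\frac1\ell\sum_{x=r}^{r'-1}\tau_{-x}D_xg+\frac1\ell\,\tau_{1-r}\partial_rg-\frac1\ell\,\tau_{-r'}\partial_{r'}g .
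\end{equation}

\emph{Interior terms.} For $r\le x<r'$, we have $D_xg=\E[p_{r-1}^2p_{r'+1}^2D_x\hat v|\cB]$. By \eqref{e:vhat}, we may replace $D_x\hat v$ by $\zeta_x$ in the first term of \eqref{e:DG}, at a cost $o(1)$. Approximating $\zeta$ by local functions shows that
\[
\bigl\|\E[p_{r-1}^2p_{r'+1}^2\zeta_x|\cB]-\zeta_x\bigr\|_x
\]
is bounded, and tends to $0$ as the distance from $x$ to $\{r,r'\}$ grows. So the first term of \eqref{e:DG} is within $C\theta+o(1)$ of $\zeta$ in the norm $\|\cdot\|_0$.

\emph{Boundary terms.} We treat the left end, the right end being symmetric. The quantity to estimate is $\E[\bar a(h_r)(\partial_rg)^2]$. By the mirror image of \eqref{e:edge},
\[
\partial_rg=\E\bigl[p_{r'+1}^2\bigl(p_{r-1}^2D_{r-1}\hat v+(p_{r-1}^2-1)\hat v\bigr)\big|\cB\bigr].
\]
There are constants $c_y\in[0,1]$ such that
\[
p_{r-1}^2-1=\frac1k\sum_{y=r-k}^{r-1}(p_y^2-1)+\sum_{y=r-k}^{r-2}c_y(p_{y+1}^2-p_y^2).
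\]
This splits $\partial_rg$ into three terms $T_1+T_2+T_3$.

The term $T_1$ contains $D_{r-1}\hat v$. By \eqref{e:acons}, \eqref{e:good} and \eqref{e:vhat},
\[
\E[\bar a(h_r)T_1^2]\le C\,\E[w(h_r)^2a_{r-1}(D_{r-1}\hat v)^2]\le C\ell^{3/2}.
\]
The term $T_2$ contains the average of $p_y^2-1$. By independence, $|T_2|\le Ck^{-1/2}\sup|\hat v|=o(\ell)$ pointwise, and $\E\bar a(h_r)<\infty$.

For $T_3$ we use \eqref{e:ibp}, the Cauchy--Schwarz inequality and \eqref{e:acons}, which give
\[
T_3^2\le Ck\,\E[\mathsf e|\cB],\qquad\mathsf e=\sum_{y\le2k}a_y(D_y\hat v)^2 .
\]
We now average over the $k$ values of $r$. By \eqref{e:good} and \eqref{e:vhat},
\[
\frac1k\sum_r\E[\bar a(h_r)T_3^2]\le C\,\E\Bigl[\mathsf e\sum_rw(h_r)\Bigr]\le C\ell\,\E\mathsf e\le(C\theta+o(1))\ell^2 .
\]
The same bound holds for the sum of the contributions of both ends. Hence some $r$ satisfies
\[
\|D_0\Gamma_G-\zeta\|_0\le C\sqrt\theta+o(1).
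\]
This is arbitrarily small if we choose first $\theta$ and then $\ell$.

\emph{Smoothing.} It remains to replace $G$ by an element of $\cG$. The function $G$ is bounded and has bounded support in $(0,\infty)^\Lambda$, where $\Lambda=[r,r']$. Let $\varrho$ be a smooth probability density supported in $[1,2]$, and set
\[
G_\delta(h)=\int G(h+\delta s)\prod_{x\in\Lambda}\varrho(s_x)\,ds .
\]
Then $G_\delta\in\cG$, and $G\mapsto G_\delta$ commutes with derivatives.

On bounded sets, each of the weights $a_x$, $\bar a(h_r)$, $\bar a(h_{r'})$ is comparable to a nondecreasing function, by Lemma~\ref{lem:a} and \eqref{e:acons}. Also, \eqref{e:omega} gives $\nu'(t)\le C\sqrt{h/t}\,\nu'(h)$ for $t\le h$ in a bounded set. Hence
\[
\int_{\delta s<h}\nu'(h-\delta s)\varrho(s)\,ds\le C\nu'(h),
\]
uniformly in $\delta\le1$. By Jensen's inequality, the smoothing operators are uniformly bounded in each of the weighted $L^2$ spaces occurring in \eqref{e:DG}, for functions with a given bounded support. They converge to the identity on continuous functions of compact support in $(0,\infty)^\Lambda$, which are dense. Therefore $\|D_0\Gamma_{G_\delta}-D_0\Gamma_G\|_0\to0$ as $\delta\to0$.
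\end{proof}

\end{document}
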